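# The BCOV equations for Calabi–Yau complete intersections of arbitrary Picard rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the BCOV Feynman rule, Yamaguchi–Yau finite generation and the holomorphic anomaly equations, in all genera, for the Gromov–Witten potentials of a large class of compact Calabi–Yau threefolds. The class contains all nef complete intersections in projective toric orbifolds whose divisor classes come from the ambient space, and all smooth anticanonical divisors in Fano fourfolds. For these threefolds we also prove the transcendence degree conjecture of Alim, Movasati, Scheidegger and Yau, and show that the potentials of all genera converge on a common domain. In the toric case the holomorphic ambiguities are rational functions of the mirror coordinates, of degree linear in the genus.

## 1. Introduction

### 1.1 The problem and previous results

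A Calabi–Yau threefold is a smooth connected projective threefold $X$ with trivial canonical bundle and $b_1=0$. Put $h=b_2(X)$ and $\chi=\chi(X)$. Let $F_g(t)$ be its genus $g$ Gromov–Witten potential, a series in $Q^d=e^{t\cdot d}$ for $t\in H^2(X)$. We include the classical terms $t^3/6$ in $F_0$ and $-c_2\cdot t/24$ in $F_1$. For $2g-2+n>0$, let $F_{g,n}$ be the tensor of $n$-th derivatives of $F_g$, and write $C_{abc}$ for $F_{0,3}$.

Bershadsky, Cecotti, Ooguri and Vafa [BCOV] predicted that $F_g$ is a sum of Feynman graphs built from lower genera, plus a "holomorphic ambiguity" which is a function on an algebraic moduli space. Yamaguchi–Yau [YY] and Alim–Länge [AL] deduced that all $F_g$ should lie in one finitely generated differential ring. Alim, Movasati, Scheidegger and Yau [AMSY] expressed this structure through vector fields on a B-model moduli space $\mathsf T$ of dimension
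$$a_h=\tfrac12(3h^2+7h+4).$$
They asked for its construction in the A-model and made the following conjecture.

**Conjecture** ([AMSY, Conjecture 1]). *The field generated by $C_{abc}$, $\exp F_1$, the $F_g$ with $g\ge2$, and all their derivatives has transcendence degree at most $a_h$ over $\mathbb C$.*

For compact threefolds the best previous results are these.

- For the quintic, finite generation and the anomaly equations are due to Chang–Guo–Li [CGL1, CGL2] and Guo–Janda–Ruan [GJR]. With Zinger's genus one formula [Zi], they give the conjecture for the quintic.
- Lei [Le] treated the one-parameter hypersurfaces of degrees 6, 8 and 10. Chang–Guo–You–Zhang [CGYZ] proved the conifold gap for these four hypersurfaces.
- Mixed-Spin-P moduli spaces have been constructed for toric complete intersections [CGLLZ]. The corresponding BCOV predictions are described in [CGYZ] as work in progress.
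- For the Schoen threefold, Oberdieck–Pixton [OP] proved modularity and anomaly equations in the fibre directions, one base degree at a time.

To my knowledge, the full structure has not been proved for any complete intersection with $h\ge2$.

### 1.2 Results

An *orbifold* is a smooth connected Deligne–Mumford stack with projective coarse space and trivial generic isotropy.

**Definition.** A *Fano host* of $X$ is an orbifold $Y$ with $-K_Y$ ample and a $\mathbb C^*$-action such that:

1. $X$ is a connected component of the fixed locus, and $Y$ has trivial isotropy along $X$;
2. restrictions of equivariant line bundles span $H^2(X,\mathbb Q)$;
3. for each other fixed component, some equivariant line bundle has different weights on that component and on $X$.

**Proposition 1.** *Let $X$ lie in the locus of trivial isotropy of an orbifold $P$, and suppose that $\operatorname{Pic}P$ spans $H^2(X,\mathbb Q)$. Then, after a deformation, $X$ has a Fano host in each of the following cases.*

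*(i) $P$ is Fano and $X=Z_1\cap\dots\cap Z_r$, where the $Z_j$ are smooth divisors with normal crossings.*

*(ii) $P$ is toric and $X$ is a transverse complete intersection of sections of globally generated line bundles.*

Case (ii) includes all Batyrev and Batyrev–Borisov threefolds whose divisor classes are toric, such as the bicubic in $\mathbb P^2\times\mathbb P^2$ and the elliptic threefold $X_{18}$. Case (i) includes general complete intersections in Grassmannians and every smooth anticanonical divisor in a smooth Fano fourfold. It also includes the general Schoen threefold, with $h=19$: take for $P$ the product of $\mathbb P^1$ and two del Pezzo surfaces of degree one.

We work over $\Bbbk=\overline{\mathbb Q}$. Cohomological degrees are complex degrees, and a variable $z$ has degree 1. For an operator $M(z)$ put $M^\dagger(z)=M(-z)^*$, the adjoint being taken for the Poincaré pairing. Let
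$$G=\{B(z)\in \operatorname{End}(H^{\rm ev}(X))[z]\ :\ \deg B=0,\ B^\dagger B=1\}.$$
Setting $z=1$ identifies $G$ with the block triangular symplectic group of [AMSY], so $h+\dim G=a_h$. Define a character $b$ by $B^{-1}1=b(B)\,1$.

Let $\Omega^X_{g,n}$ be the Gromov–Witten classes of $X$, with values in $H^*(\overline M_{g,n})$. The group $G$ acts on such classes, with even insertions, by
$$(B\bullet\Omega)_{g,n}=b(B)^{-(2g-2+n)}\,(B.\Omega)_{g,n},$$
where $B.\Omega$ is Givental's graph sum, recalled in §3.1.

**Theorem A.** *Suppose $X$ has a Fano host. Then there are*

- *a basis $p_1,\dots,p_h$ of $H^2(X,\mathbb Q)$ consisting of integral ample classes, with $t=\sum t^ap_a$,*
- *a formal change of variables $Q_a=e^{t^a}=c_aq_a(1+O(q))$ with $c_a\in\Bbbk^\times$,*
- *an étale $\Bbbk[q]$-algebra $\mathcal A\subset\Bbbk[[q]]$, and*
- *an element $B=1+O(q)$ of $G(\Bbbk[[q]])$,*

*with the following property. Put $\theta_i=q_i\partial/\partial q_i$, and let $\nabla^X_i=\theta_i-z^{-1}(\theta_it)*$ be the quantum connection. Then $B\nabla_i^XB^{-1}$ and all the classes $(B\bullet\Omega^X)_{g,n}$ have coefficients in $\mathcal A$.*

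Thus one transformation makes the theory algebraic in all genera. To state the consequences, let $\varpi=b(B)$, let $J=(\theta_it^a)$, and let $\mathcal R$ be the ring generated by $\mathcal A$ and the entries of $B^{\pm1}$. For $v=\sum v^ap_a$, the BCOV partition function is
$$Z(\hbar,v,y)=(1-y)^{1-\chi/24}\exp\sum_{2g-2+n>0}\hbar^{g-1}(1-y)^{2-2g-n}\frac{F_{g,n}(v,\dots,v)}{n!}.\tag{1.1}$$
We write $\partial_a=\partial/\partial v^a$ and sum over repeated indices.

**Theorem B.** *Suppose $X$ has a Fano host. The data of Theorem A can be chosen so that the following hold.*

1. *(Finite generation.) The finitely generated ring $\mathcal R$ is closed under the $\partial/\partial t^a$ and contains all $F_{g,n}$.*
2. *(Feynman rule.) There are $S^{ab},S^a,S,\ell_a\in\mathcal R$ such that, with $\Delta=\frac12S^{ab}\partial_a\partial_b+S^a\partial_a\partial_y+S\partial_y^2$, all coefficients of*
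$$\log\,(e^{\hbar\Delta}Z)(\varpi^{-2}\hbar,\ Jv,\ y-\ell\cdot Jv)$$
*lie in $\mathcal A$. In particular, for $g\geq 2$, so does the holomorphic ambiguity*
$$f_g=\varpi^{2-2g}\big(F_g+\text{sum of the genus $g$ BCOV graphs with at least one edge}\big).$$
3. *(Anomaly equations.) The affine variety $\mathsf T=\operatorname{Spec}\mathcal A[q^{-1}]\times G$ has a frame of regular vector fields $\mathsf R_a$ and $\mathsf R_r$, $r\in\operatorname{Lie}G$, as in [AMSY, Theorem 1]. The $F_{g,n}$ are restrictions of regular functions on $\mathsf T$ to a formal leaf of the $\mathsf R_a$. These functions satisfy the algebraic anomaly equations (5.3)–(5.5) on all of $\mathsf T$.*
4. *(Convergence.) All the series $F_{g,n}$ converge on one neighbourhood of $Q=0$.*
5. *The conjecture of [AMSY] holds for $X$.*

In the toric case we can identify the algebraic coordinates. Let $X$ be as in Proposition 1(ii), cut out by $L_1,\dots,L_r$. Suppose that $\sum L_j=\sum D_i$, the sum of the toric divisors. Put
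$$(a)_n=\frac{\prod_{k\le n}(a+kz)}{\prod_{k\le0}(a+kz)},\qquad I_d=\frac{\prod_j(L_j)_{L_j\cdot d}}{\prod_i(D_i)_{D_i\cdot d}}\bigg|_X,$$
$$I_X(x,z)=\sum_dx^dI_d=\varpi_0(x)\big(1+\sigma_0(x)/z+O(z^{-2})\big),$$
where $d$ runs over the lattice points of the Mori cone of $P$. Then $\varpi_0$ is the fundamental period and $Q^d=x^de^{\sigma_0(x)\cdot d}$ is the usual mirror map.

**Theorem C.** *In this situation there is $B\in G(\mathbb Q[[x]])$, determined by genus zero data, with $b(B)=\varpi_0$ and the following properties under the mirror map. The connection $B\nabla^XB^{-1}$ is rational in $x$. There are a nonzero Laurent polynomial $\delta(x)$ and a constant $c$ such that, for all $(g,n)$,*
$$\delta^{2g-2+n}\,(B\bullet\Omega^X)_{g,n}$$
*is a Laurent polynomial in $x$ of degree at most $c(2g-2+n)$. In particular, $\delta^{2g-2}f_g$ is a Laurent polynomial of degree at most $c(2g-2)$.*

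I do not know whether every Calabi–Yau threefold has a Fano host, so the conjecture remains open in full generality. I also do not identify $\delta$ with the discriminant. For the quintic, the degree bounds in [CGL2, GJR] are sharper.

### 1.3 Method

The Gromov–Witten classes of a Fano host are polynomial in $q$. Localization expresses them as a Givental transform of the theory of the fixed locus (§3). The transformation is transcendental, and we know nothing about the other fixed components. Nevertheless, the projector onto the summand belonging to $X$ is algebraic, and so is a natural lattice in that summand. Taking leading terms with respect to this lattice reduces Givental's loop group to the finite-dimensional group $G$ (§4).

The strategy of factoring the $R$-matrix of a polynomial master theory is due to Chang–Guo–Li. Our hosts are orbifold modifications of the master spaces of Fan–Lee [FL] and Iritani [Ir]. The localization argument follows Givental [Gi] and Coates–Givental–Tseng [CGT]. Step 1 of §4.2 is the classical formal block diagonalization of a connection, and §5 uses Witten's view of $Z$ as a wave function [Wi].

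## 2. Construction of Fano hosts

**Proof of Proposition 1(i).** Let $L_j=\mathcal O(Z_j)$ and fix an integer $\rho\ge1$. Blow up $P\times\mathbb P^1$ along $Z_j\times\{0\}$, and take the $\rho$-th root stack along the strict transform of $P\times\{0\}$. Call the result $Y_j$. Put
$$Y=Y_1\times_P\dots\times_PY_r,$$
with $\mathbb C^*$ acting on each $\mathbb P^1$ in the standard way.

The map $Y_j\to P$ is smooth except along a copy of $Z_j$. There it has the local form $n^+n^-=f_j$, where $f_j$ defines $Z_j$ and $n^\pm$ have weights $\pm1$. The $f_j$ that vanish at a point are part of a coordinate system, so $Y$ is smooth.

The fixed locus of $Y_j$ consists of this copy of $Z_j$, the divisor $U_j$ at infinity, and the root divisor $V_j$. Hence $X$ is a fixed component of $Y$, with trivial isotropy. Every other fixed component lies in some $U_j$ or $V_j$. The corresponding line bundle has nonzero weight there and weight zero on $X$. This proves conditions 1–3.

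It remains to make $Y$ Fano. Choose an ample class $\mathsf H$ on $P$ such that $\mathsf H$ and all $\mathsf H-L_j$ are globally generated. The ideal of $Z_j\times\{0\}$ is generated by $f_j$ and a coordinate on $\mathbb P^1$, so $\mathsf H+\rho V_j$ is nef. The class $U_j$ is also nef. The formulas for the canonical class of a blow-up and of a root stack give
$$-K_Y=-K_P+\sum_j(U_j+V_j)=\Big(-K_P-\frac r\rho\mathsf H\Big)+\sum_j\Big(U_j+V_j+\frac1\rho\mathsf H\Big).\tag{2.1}$$
The class $U_j+V_j$ has degree $1+1/\rho$ on a smooth fibre of $Y_j\to P$. On the two components of a singular fibre it has degrees $1$ and $1/\rho$. So the last sum in (2.1) is nef and relatively ample over $P$. For large $\rho$ the first term is ample on $P$, and then $-K_Y$ is ample. ∎

**Proof of Proposition 1(ii).** Write $P$ as a GIT quotient of an affine space, with coordinates of weights $D_i$. An ample class is a nonnegative rational combination of the $D_i$. So there are integers $m_i\ge1$ with $\sum m_iD_i$ ample.

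Repeat the $i$-th coordinate $m_i$ times and keep the stability condition. This is the simplicial wedge construction. The quotient $P'$ is a toric orbifold with the same ample cone, and it is Fano because $-K_{P'}=\sum m_iD_i$.

A line bundle is globally generated exactly when every semistable set of coordinates supports a monomial of its weight. Thus the $L_j$ remain globally generated on $P'$. By Bertini's theorem, the added coordinate hyperplanes and general members of the $|L_j|$ are smooth with normal crossings. Their intersection is a deformation of $X$. Now apply (i). ∎

## 3. Localization

### 3.1 Notation and standard facts

Let $H$ be a super vector space with a nondegenerate pairing $\eta$. All operators are even, and Koszul signs are suppressed. Let $R(z)$ be a power series with $R^\dagger R=1$; we call it *symplectic*.

For a cohomological field theory (CohFT) $\Omega$, the class $(R.\Omega)_{g,n}(a_1,\dots,a_n)$ is a sum over stable graphs $\Gamma$, weighted by $1/|\operatorname{Aut}\Gamma|$. One places $\Omega$ at the vertices, $R(\psi_i)^{-1}a_i$ on the legs, and
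$$\frac{\eta^{-1}-\big(R(\psi)^{-1}\otimes R(\psi')^{-1}\big)\eta^{-1}}{\psi+\psi'}\tag{3.1}$$
on the edges, and pushes forward to $\overline M_{g,n}$. No translation is included. This is a left group action, and it preserves the flat unit axiom when $R1=1$ [PPZ, §2]. It commutes with multiplication by $c^{2g-2+n}$. Elements of $G$ act as the identity on $H^3(X)$.

Fix a Fano host $Y$, with fixed locus $F$. Choose equivariant ample classes $p_1,\dots,p_k$ that are integral on curves, have weight zero on $X$, and span $H^2(X)$. By condition 3 we may assume that $p_1$ has nonzero weight on every other fixed component. Put
$$q^\beta=\prod q_i^{p_i\cdot\beta},\qquad \mathcal O=\Bbbk[[q]],\qquad \mathfrak m=(q_1,\dots,q_k).$$

Let $H$ be the equivariant Chen–Ruan cohomology of $Y$, with the equivariant parameter set to 1. Localization identifies $(H,\eta)$ with the state space of the theory of $F$ twisted by the inverse Euler class of its normal bundle. Write $H=H_X\oplus H'$, where $H_X$ is the summand belonging to $X$. For orbifolds we use the usual conventions [AGV, Ts]. In particular, $\psi$-classes are those of the coarse curve.

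Consider either the theory of $Y$ or the twisted theory of $F$, with an even background $\mathbf t(z)\in\mathfrak mH[[z]]$. Define $[\![f_1,\dots,f_n]\!]_g$ as follows. Insert the descendants $f_i(\psi_i)$ and $m$ copies of $\mathbf t(\psi)$, sum over $m$ and $\beta$ with weight $q^\beta/m!$, and push forward to $\overline M_{g,n}$. For constant $f_i$ these classes form a CohFT $\Omega$. Write $\langle\!\langle\cdots\rangle\!\rangle$ for the corresponding genus zero integrals, and define $\mathcal S(z)$ by
$$\eta(\mathcal S(z)a,a')=\eta(a,a')+\Big\langle\!\!\Big\langle\frac a{z-\psi},a'\Big\rangle\!\!\Big\rangle .$$
Let $[\ ]_+$ denote the part with nonnegative powers of $z$. We use two standard identities [KM; Ge; CG, Appendix 2]:
$$[\![f_1,\dots,f_n]\!]_g=\Omega_{g,n}\big([\mathcal Sf_1]_+(\bar\psi_1),\dots,[\mathcal Sf_n]_+(\bar\psi_n)\big),\tag{3.2}$$
$$\frac{\eta(a,a')}{z+w}+\Big\langle\!\!\Big\langle\frac a{z-\psi},\frac {a'}{w-\psi}\Big\rangle\!\!\Big\rangle=\frac{\eta(\mathcal S(z)a,\mathcal S(w)a')}{z+w}.\tag{3.3}$$
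Here $\bar\psi_i$ is the cotangent class on $\overline M_{g,n}$. Identity (3.3) implies $\mathcal S^\dagger\mathcal S=1$.

Both identities hold for descendant backgrounds. For (3.2), the boundary formula for $\psi_i-\bar\psi_i$ is unaffected by the insertions at the other points. For (3.3), genus zero two-point functions at any background equal those at a suitable primary background.

On $Y$ we use a background $\tau\in\mathfrak mH$ that is a polynomial in $q$ whose coefficients have Chen–Ruan degree less than 1. Outside §6 one may take $\tau=0$. Denote the resulting objects by $\Omega^Y$ and $\mathcal S_Y$.

**Lemma 2.** *The class $\Omega^Y_{g,n}$ is polynomial in $q$, of degree $O(2g-2+n)$.*

*Proof.* Use a homogeneous basis of non-localized equivariant cohomology. The term with curve class $\beta$ and background insertions $\tau_1,\dots,\tau_m$ is a non-localized equivariant class of degree
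$$(g-1)\dim Y+\sum\deg a_i-c_1(Y)\cdot\beta-\sum_j(1-\deg\tau_j).$$
It vanishes if this number is negative. Since $c_1(Y)$ is ample, this bounds $p_i\cdot\beta$ and $m$ linearly in $2g-2+n$. ∎

In particular, the quantum multiplication operators $C_i=(p_i+\theta_i\tau)*$ are polynomial in $q$. The quantum differential equation and the divisor equation give
$$\nabla_i:=\theta_i-C_i/z=\mathcal S_Y\circ(\theta_i-p_i/z)\circ\mathcal S_Y^{-1}.\tag{3.4}$$
By localization, each $q$-coefficient of $\mathcal S_Y(z)$ is rational in $z$. We expand it at $z=0$.

### 3.2 The localization formula

**Proposition 3.** *There is a background $\mathbf t$ for the twisted theory of $F$, with associated $\Omega^F$ and $\mathcal S_F$, such that $R=\mathcal S_Y\mathcal S_F^{-1}$ is a symplectic power series in $z$, $R\equiv1\bmod\mathfrak m$, and*
$$\Omega^Y=R.\Omega^F.$$

*Proof.* Apply virtual localization [GP]. Call a component of a fixed stable map *flat* if it maps into $F$, and *moving* otherwise. A moving component is rational and has at most two special points. The cotangent weights at these points are nonzero.

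At a node between a flat and a moving component, the smoothing parameter has nonzero weight. Such a node therefore persists over a connected component of the fixed locus, and its normal class $-\psi-\psi'$ is invertible there. The gluing axiom and the self-intersection formula give the usual cutting rule: after cutting at such nodes, the localization contribution is the product of the contributions of the pieces, with $\eta^{-1}/(-\psi-\psi')$ at each cut.

The rule is the same at an orbifold node, where the factor from its automorphisms cancels the factor in its normal class. We never evaluate the moving pieces, so one-dimensional orbits need not be isolated.

Let $\phi_\mu,\phi^\mu$ be dual bases of $H$. A superscript "mov" retains only the fixed loci on which the markings carrying $\phi_\mu$ or $\phi_\nu$ lie on moving components. Define
$$\mathbf t(z)=\tau+\phi^\mu\Big\langle\!\!\Big\langle\frac{\phi_\mu}{-z-\psi}\Big\rangle\!\!\Big\rangle_Y^{\rm mov},\qquad
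\mathcal L(z)a=a+\phi^\mu\Big\langle\!\!\Big\langle\frac{\phi_\mu}{-z-\psi},a\Big\rangle\!\!\Big\rangle_Y^{\rm mov},$$
$$\mathcal V(z,w)=\phi^\mu\otimes\phi^\nu\Big\langle\!\!\Big\langle\frac{\phi_\mu}{-z-\psi},\frac{\phi_\nu}{-w-\psi}\Big\rangle\!\!\Big\rangle_Y^{\rm mov}.$$
These are power series in $z$ and $w$, because the relevant $\psi$-classes have nonzero weights.

Take a fixed map contributing to $\Omega^Y_{g,n}$. Every moving component is contracted by stabilization to $\overline M_{g,n}$. Cut out the maximal connected flat subcurves that are not contracted. Each remaining piece has genus zero and is of one of three kinds:

- it has one attaching node and none of the $n$ markings;
- it has one attaching node and one of the $n$ markings;
- it has two attaching nodes and none of the $n$ markings.

These pieces are counted by $\mathbf t-\tau$, $\mathcal L-1$ and $\mathcal V$ respectively. Thus $\Omega^Y$ is a sum over stable graphs, whose vertices are descendant classes of $F$ with background $\mathbf t$, whose legs carry $\mathcal L$, and whose edges carry $\mathcal V$. By (3.2), it is the graph sum with vertices $\Omega^F$, legs $[\mathcal S_F\mathcal L]_+$ and edges $[(\mathcal S_F\otimes\mathcal S_F)\mathcal V]_+$. It remains to identify these legs and edges.

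For a power series $f(z)$, put
$$f^\sharp=f+\phi^\mu\Big\langle\!\!\Big\langle\frac{\phi_\mu}{-z-\psi},f(\psi)\Big\rangle\!\!\Big\rangle_F.$$
Replace $z$ by $-z$ in (3.3), put $a'=f(w)$, and take the residue in $w$. This gives
$$f^\sharp=\mathcal S_F^{-1}[\mathcal S_Ff]_+.\tag{3.5}$$

Now localize
$$\mathcal S_Y(z)^{-1}a=a+\phi^\mu\Big\langle\!\!\Big\langle\frac{\phi_\mu}{-z-\psi},a\Big\rangle\!\!\Big\rangle_Y.$$
The first marking lies either on a moving component or on a maximal flat subcurve, which we cut out. Hence $\mathcal S_Y^{-1}a=(\mathcal La)^\sharp$. By (3.5),
$$[\mathcal S_F\mathcal L]_+=\mathcal S_F\mathcal S_Y^{-1}=R^{-1}.$$
In particular $R$ is a power series in $z$.

Apply the same argument at both markings of the two-point function. The $Y$-function equals the $F$-function plus $\mathcal V^{\sharp\sharp}$. By (3.3), this says
$$(z+w)\mathcal V^{\sharp\sharp}=\big(\mathcal S_F(z)^{-1}\otimes\mathcal S_F(w)^{-1}-\mathcal S_Y(z)^{-1}\otimes\mathcal S_Y(w)^{-1}\big)\eta^{-1}.$$
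Apply $\mathcal S_F(z)\otimes\mathcal S_F(w)$ and use (3.5) in each variable. The edge term is then exactly (3.1). ∎

## 4. Extracting the Calabi–Yau threefold

### 4.1 The leading term

Let $N=\bigoplus N_w$ be the weight decomposition of the normal bundle of $X$. Division by a fixed square root of its equivariant Euler class identifies $(H_X,\eta)$ with $H^*(X)$ and its Poincaré pairing. The *degree* of a vector or operator on this space counts cohomological degree and powers of $z$. The variables $q$ have degree zero.

**Lemma 4.** *There are $u\in\mathfrak m$, $\sigma\in\mathfrak mH^2(X)$ and $c\in\mathcal O^\times$ such that, under the substitution*
$$Q^d=q^d\,e^{\sigma\cdot d}\prod_ww^{-c_1(N_w)\cdot d},\tag{4.1}$$
*the following hold.*

*(a) For homogeneous $a_i\in H_X$ and $n\geq1$, the class $\Omega^F_{g,n}(a_1,\dots,a_n)$ equals $c^{2g-2+n}\Omega^X_{g,n}(a_1,\dots,a_n)$, which has degree $3g-3+\sum\deg a_i$, plus terms of higher degree.*

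*(b) We have $\mathcal S_F|_{H_X}=e^{u/z}(\mathcal S_X+\text{terms of positive degree})$. Here $\mathcal S_X=1+\sigma/z+\cdots$ on the unit, $\mathcal S_X$ has degree zero, and $\mathcal S_X(\theta_i-p_i/z)\mathcal S_X^{-1}=\nabla_i^X$.*

*Proof.* Restrict $\mathbf t$ to $X$ and put $\mathbf t_u=[e^{u/z}\mathbf t]_+-u$. Then $d\mathbf t_u/du=[\mathbf t_u/z]_+-1$. By the string equation, replacing $\mathbf t$ by $\mathbf t_u$ leaves $\Omega^F$ unchanged and multiplies $\mathcal S_F$ by $e^{-u/z}$. The formal implicit function theorem gives a unique $u\in\mathfrak m$ for which $\mathbf t_u$ has no degree zero term. Write its degree one term as $(1-y)\sigma+yz$.

The space $\overline M_{g,n+m}(X,d)$ has virtual dimension $n+m$. Its twisting class is
$$\prod_ww^{(g-1)\operatorname{rk}N_w-c_1(N_w)\cdot d}\,(1+\text{terms of positive degree}).$$
So the terms of lowest possible degree come from the scalar part of this class and the degree one part of $\mathbf t_u$.

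The dilaton equation sums the insertions of $y\psi$, and the divisor equation then sums those of $\sigma$. This gives (a), with $c=(1-y)^{-1}\prod_w w^{\operatorname{rk}N_w/2}$.

The same count for two-point functions gives (b). The operator $\mathcal S_X$ is that of the untwisted theory of $X$, with background $\sigma$ and Novikov variables $q^d\prod w^{-c_1(N_w)\cdot d}$. Its differential equation is the analogue of (3.4), with $\theta_it=p_i+\theta_i\sigma$. ∎

By (3.4),
$$R^{-1}\nabla_iR=\mathcal S_F(\theta_i-p_i/z)\mathcal S_F^{-1}.$$
This operator preserves both $H_X$ and $H'$. By Lemma 4(b),
$$R^{-1}\nabla_iR\,|_{H_X}=\nabla_i^X-\frac{\theta_iu}{z}+\text{terms of positive degree}.\tag{4.2}$$

Put $V=R(0)H_X$, $V'=R(0)H'$ and $N_i=C_i-\theta_iu$. Comparing coefficients of $z^{-1}$ shows that $N_i$ preserves $V$ and $V'$. It also shows that $R(0)^{-1}N_iR(0)$ strictly raises cohomological degree on $H_X$. So $N_i$ is nilpotent on $V$. On $V'$ the operator $N_1$ is invertible, since modulo $\mathfrak m$ it is multiplication by $p_1$.

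In particular, $\theta_iu$ is an eigenvalue of the polynomial matrix $C_i$. It is therefore algebraic over $\Bbbk(q)$.

### 4.2 The algebraicity theorem

Call a ring *differential* if it is stable under all $\theta_i$. Let $e(z)$ be the $H_X$-component of $R^{-1}1$, and let $e_0\in\mathcal O^\times$ be its degree zero part.

**Proposition 5.** *Let $\mathbb K\subset\operatorname{Frac}\mathcal O$ be a differential field containing $\Bbbk(q)$ and all $\theta_iu$. There are $B\in G(\mathcal O)$, with $B\equiv1\bmod\mathfrak m$, and a finite set $\Sigma\subset\mathbb K\cap\mathcal O$, with the following properties.*

*(a) Every differential $\Bbbk[q]$-algebra $\mathcal A\subset\mathbb K$ containing $\Sigma$ contains all coefficients of $B\nabla_i^XB^{-1}$ and of $B\bullet\Omega^X$.*

*(b) If such an $\mathcal A$ is finitely generated over a differential subfield, then the coefficients of $(B\bullet\Omega^X)_{g,n}$ are polynomials of degree $O(2g-2+n)$ in its generators.*

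*(c) $e_0/b(B)\in\mathbb K$.*

*Proof.* The ring $\mathcal O_{\mathbb K}=\mathbb K\cap\mathcal O$ is local, with residue field $\Bbbk$. Each step below adds finitely many of its elements to $\Sigma$. "Defined over $\mathcal A$" refers to any $\mathcal A$ as in (a).

**Step 1: the projector.** Let $\Pi_X$ be the orthogonal projector onto $H_X$, and put
$$\Pi(z)=R\,\Pi_XR^{-1}=\sum_{l\ge0}\Pi_lz^l.$$
Then $\Pi_0$ is the projector onto $V$ along $V'$. Over $\operatorname{Frac}\mathcal O$, these spaces are the kernel and image of a high power of $N_1$. So $\Pi_0$ has entries in $\mathcal O_{\mathbb K}$.

The projector $\Pi$ commutes with $\nabla_1$. Together with $\Pi^2=\Pi$, this gives, for $l\geq1$,
$$[C_1,\Pi_l]=\theta_1\Pi_{l-1},\qquad \Pi_0\Pi_l+\Pi_l\Pi_0-\Pi_l=-\sum_{0<j<l}\Pi_j\Pi_{l-j}.\tag{4.3}$$
Consider the linear map
$$M\longmapsto[C_1,M]^{\rm off}+\Pi_0M+M\Pi_0-M,$$
where "off" denotes the off-diagonal blocks for $V\oplus V'$. It acts by $\pm1$ on the diagonal blocks. It is invertible on the off-diagonal blocks, because $N_1$ is nilpotent on $V$ and invertible on $V'$. So it is invertible over $\mathcal O_{\mathbb K}$.

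Put into $\Sigma$ the entries of its inverse, the entries of $\Pi_0$, and the $\theta_iu$. By (4.3), every $\Pi_l$ is defined over $\mathcal A$.

**Step 2: splitting off $X$.** Put
$$\Theta=\Pi\Pi_0+(1-\Pi)(1-\Pi_0)=1+O(z),\qquad A=\Theta(\Theta^\dagger\Theta)^{-1/2}.$$
We have $\Pi^\dagger=\Pi$ and $\Theta\Pi_0=\Pi\Theta$, so $\Theta^\dagger\Theta$ commutes with $\Pi_0$. Therefore $A$ is symplectic, is defined over $\mathcal A$, and satisfies $A\Pi_0=\Pi A$.

Next we choose a frame of $V$ over $\mathcal O_{\mathbb K}$. For $a\in H^{\rm ev}(X)$, the vectors $N_iN_j\Pi_0a$ lie in $R(0)(H^4\oplus H^6)$. By hard Lefschetz they span it modulo $\mathfrak m$. So the even part of $V$ has a Lagrangian summand defined over $\mathcal O_{\mathbb K}$, and its form is hyperbolic. The form on the odd part is symplectic.

Hence there is an isometry $\iota:V\to H^*(X)\otimes\mathcal O$ defined over $\mathcal O_{\mathbb K}$. After composing with a constant isometry, $\iota\equiv1\bmod\mathfrak m$. Add the entries of $\iota\Pi_0$ and $\iota^{-1}$ to $\Sigma$, and put
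$$D=\iota A^{-1}R|_{H_X}.$$
This is a symplectic power series with $D\equiv1\bmod \mathfrak m$.

The operator $A^{-1}R$ takes $H_X$ to $V$ and $H'$ to $V'$. So its edge term (3.1) has no mixed components. The classes $\Omega^F$ vanish on mixed insertions, and stable graphs are connected. Thus, for $n\ge1$, Proposition 3 gives
$$(D.\Omega^F|_{H_X})_{g,n}(a_1,\dots,a_n)=(A^{-1}.\Omega^Y)_{g,n}(\iota^{-1}a_1,\dots,\iota^{-1}a_n).\tag{4.4}$$
By Lemma 2, these classes are defined over $\mathcal A$.

Let $\nabla_i^\circ$ be the operator (4.2) with the scalar term $-\theta_iu/z$ removed. Then
$$\nabla_i':=D\nabla_i^\circ D^{-1}=\iota A^{-1}(\nabla_i+\theta_iu/z)A\iota^{-1},\qquad De=\iota A^{-1}\Pi1$$
are also defined over $\mathcal A$.

**Step 3: removing negative degrees.** Let $\mathfrak n$ be the negative degree part of $\operatorname{End}(H^{\rm ev}(X))[z]$. It is a finite-dimensional nilpotent algebra. There is a unique $M\in1+\mathfrak n\otimes\mathcal O$ such that $MD$ has no terms of negative degree. Indeed, this is a square linear system whose matrix is the identity modulo $\mathfrak m$. On the odd part $H^3(X)$ no negative degrees occur, and we let $M$ act there as the identity.

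The operator $(M^\dagger)^{-1}D=((MD)^\dagger)^{-1}$ also has no terms of negative degree. By uniqueness, $M$ is symplectic.

We claim that $M$ is defined over $\mathbb K$. Consider the lattice
$$\Lambda=\bigoplus_{j=0}^3z^{-j}H^{2j}(X)\otimes\mathcal O[[z]]$$
of vectors with no terms of negative degree. An operator has no terms of negative degree exactly when it preserves $\Lambda$.

The $\nabla_i^\circ$ preserve $\Lambda$ and reduce to $-p_i/z$ modulo $\mathfrak m$. The $p_i$ generate $H^{\rm ev}(X)$. By Nakayama's lemma, the vectors $(\nabla^\circ)^ID^{-1}1$, for multi-indices with $|I|\le3$, generate $\Lambda$. Hence $D\Lambda$ is generated by the vectors $(\nabla')^I1$, which are defined over $\mathbb K$. So $M$ is the unique solution of the conditions
$$M(\nabla')^I1\in\Lambda\qquad(|I|\le3).$$
These form a finite linear system over $\mathbb K$, and the claim follows.

Add the entries of $M$ to $\Sigma$ and replace $D$ by $MD$. The objects $D.\Omega^F|_{H_X}$ (for $n\geq 1$), $D\nabla_i^\circ D^{-1}$ and $De$ are still defined over $\mathcal A$. Now $D$ has no terms of negative degree.

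**Step 4: leading terms.** Let $D_0$ be the degree zero part of $D$, and let $B\in G(\mathcal O)$ be its restriction to even cohomology. The degree zero part of $D\nabla_i^\circ D^{-1}$ is $B\nabla_i^XB^{-1}$, which is therefore defined over $\mathcal A$. The degree zero part of $De$ is $e_0/b(B)$. This proves (c).

The edge term of $D$ has degree at least 2, and its degree 2 part is the edge term of $D_0$. Each edge also contributes codimension 1. By Lemma 4(a), a graph with $E$ edges contributes to $D.\Omega^F|_{H_X}$ in degrees at least
$$\sum_v(3g_v-3)+3E+\sum\deg a_i=3g-3+\sum\deg a_i.$$
The part of exactly this degree is $c^{2g-2+n}D_0.\Omega^X$.

On $H^3(X)$ the operator $D_0$ is independent of $z$, so it contributes no odd edge terms. Thus, for even insertions and $n\ge1$, the classes
$$(c\,b(B))^{2g-2+n}(B\bullet\Omega^X)_{g,n}$$
are defined over $\mathcal A$. Evaluating at $(g,n)=(0,3)$ on $(1,1,\mathrm{pt})$ shows that $c\,b(B)\in\mathcal O_{\mathbb K}^\times$. Add its inverse to $\Sigma$. This proves (a) for $n\ge1$. For $n=0$, apply the identity
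$$(2g-2)\Omega_{g,0}=\pi_*\big(\psi_1\Omega_{g,1}(1)\big),$$
which holds for any CohFT with flat unit.

For (b), note that $\theta_1$ raises the degree in the generators by a bounded amount. Induction in (4.3) gives $\deg\Pi_l\le c'(2l-1)$ for $l\geq1$ and a constant $c'$. So the $z^l$-coefficients of $A^{\pm1}$ have degree $O(l)$. A stable graph has at most $3g-3+n$ edges, and only terms of total $\psi$-degree at most $3g-3+n$ contribute. Now (b) follows from (4.4) and Lemma 2, since the later steps involve only finitely many fixed elements of $\mathcal A$. ∎

**Proof of Theorem A.** Take $\tau=0$ and $k=h$, with the $p_i$ restricting to a basis of $H^2(X)$. Then (4.1) has the form $Q_a=c_aq_ae^{\sigma^a}$.

Apply Proposition 5 with $\mathbb K$ the algebraic closure of $\Bbbk(q)$ in $\operatorname{Frac}\mathcal O$. The ring $\mathbb K\cap\mathcal O$ of algebraic power series is the henselization of $\Bbbk[q]$ at the origin. So $\Sigma$ lies in an étale $\Bbbk[q]$-subalgebra $\mathcal A\subset\mathcal O$. Every such algebra is differential. ∎

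## 5. Proof of Theorem B

### 5.1 Finite generation

Write $B\nabla_i^XB^{-1}=\theta_i-\omega_i$ and $B_0=B|_{z=0}$. Then
$$\omega_i=(\theta_iB)B^{-1}+z^{-1}B\,(\theta_it*)\,B^{-1}\tag{5.1}$$
has entries in $\mathcal A$. Its residue is $B_0(\theta_it*)B_0^{-1}$. Applying the residues to $1$ shows that the matrix
$$\kappa=\varpi\,B_0|_{H^2}\,J$$
has entries in $\mathcal A$. It is the identity at $q=0$. Localize $\mathcal A$ so that $\kappa$ is invertible.

Then $J^{\pm1}$ has entries in $\mathcal R$. By (5.1), $\mathcal R$ is stable under the $\theta_i$, hence under the $\partial/\partial t^a$. Finally, $\Omega^X=B^{-1}\bullet(B\bullet\Omega^X)$ is defined over $\mathcal R$, and $F_{g,n}$ is the integral of $\Omega^X_{g,n}$ on divisor classes. This proves (1).

### 5.2 The Feynman rule

Any CohFT $\gamma\bullet\Omega^X$ with $\gamma\in G$ has a flat unit and the same homogeneity as $\Omega^X$. Define its $F_{g,n}$ by integration, and its partition function $Z$ by (1.1). Let $\mathcal Z$ be its total ancestor partition function. The dilaton equation gives
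$$Z=(1-y)\,\mathcal Z|_{v+yz1}.$$
We complete series in $\hbar^{\pm1},v,y$ with respect to the weights $2,1,1$. The heat operators below are then well defined.

Let $p^a\in H^4$ be dual to $p_a$. The Lie algebra of the unipotent radical of $G$ consists of the operators $r_S+r_\ell$, where $S^{ab}$ is symmetric and
$$r_S:\ p^a\mapsto zS^{ab}p_b+z^2S^a1,\qquad \mathrm{pt}\mapsto-z^2S^ap_a-2z^3S\,1,$$
$$r_\ell:\ p_a\mapsto z\ell_a1,\qquad \mathrm{pt}\mapsto z\ell_ap^a.$$
The other basis vectors map to zero. The $r_S$ form an abelian ideal.

**Lemma 6.** *The element $r_S+r_\ell$ acts on $Z$ by $\hbar\Delta-(\ell\cdot v)\partial_y$. An element $\gamma\in G$ independent of $z$, with $b=b(\gamma)$, acts by*
$$Z\longmapsto Z(b^{-2}\hbar,\ b^{-1}\gamma^{-1}v,\ y).$$

*Proof.* The second statement is immediate from the definition. For the first, linearize the graph sum. The legs contribute $-(\ell\cdot v)\partial_y\mathcal Z$. The edges contribute $\hbar/2$ times the second derivative of $\mathcal Z$ along the bivector
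$$S^{ab}p_a\otimes p_b+S^a(z-w)(1\otimes p_a-p_a\otimes1)-2S(z^2-zw+w^2)\,1\otimes1+\ell_a(1\otimes p^a+p^a\otimes1).$$
Write $\partial_{[f]}$ for the derivative in the direction $f$. Differentiate the string equation and restrict to $v+yz1$. This gives
$$(1-y)\partial_{[1]}\partial_{[zp_a]}\mathcal Z=\partial_a\mathcal Z,\qquad(1-y)\partial_{[1]}\partial_{[z^21]}\mathcal Z=\partial_y\mathcal Z,\qquad(1-y)\partial_{[1]}\partial_{[p^a]}\mathcal Z=\frac{v^a}\hbar\mathcal Z.$$
So the restriction of $\mathcal Z$ varies by the operator
$$\frac\hbar2S^{ab}\partial_a\partial_b+\big(\hbar S^a\partial_a-\ell\cdot v\big)\Big(\partial_y-\frac1{1-y}\Big)+\hbar S\Big(\partial_y^2-\frac2{1-y}\partial_y\Big).$$
Conjugating by $1-y$ gives the stated operator. ∎

Factor $B=B_0e^{r_\ell}e^{r_S}$. By Lemma 6, the partition function of $B\bullet\Omega^X$, evaluated at $(\hbar,\kappa v,y)$, is
$$(e^{\hbar\Delta}Z)(\varpi^{-2}\hbar,\ Jv,\ y-\ell\cdot Jv).$$
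Theorem A now gives (2). Its expansion by Wick's theorem is the BCOV graph sum.

We record the genus one case. Write $\equiv$ for equality of 1-forms modulo $\sum_i\mathcal A\,dq_i/q_i$. The term of (2) of order $\hbar^0$ and linear in $v$ gives
$$dF_1+\tfrac12S^{ab}C_{abc}\,dt^c-(\tfrac\chi{24}-1)\,\ell\cdot dt\equiv0.$$
The traces of the $z^0$-term of (5.1) on $H^0$ and on $H^2$ give
$$\ell\cdot dt\equiv d\log\varpi,\qquad S^{ab}C_{abc}\,dt^c\equiv\ell\cdot dt-d\log\det B_0|_{H^2}.$$
Since $\kappa$ is invertible over $\mathcal A$, we obtain the BCOV genus one formula in differential form:
$$d\Big(F_1+\tfrac12\log\big(\varpi^{3+h-\chi/12}\det J\big)\Big)\equiv0.\tag{5.2}$$

### 5.3 The anomaly equations on $\mathsf T$

To a point $(m,\gamma)\in\mathsf T$ attach the classes $\gamma\bullet(B\bullet\Omega^X)_m$. Their integrals $F_{g,n}^{\rm alg}$ are regular functions on $\mathsf T$. Let $Z$ and $*$ now denote their partition function and product. The connection form on $\mathsf T$ is
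$$\omega=d\gamma\,\gamma^{-1}+\gamma\Big(\sum_i\omega_i\,dq_i/q_i\Big)\gamma^{-1}.$$
Because $\kappa$ is invertible, $\omega$ maps each tangent space isomorphically onto
$$\{z^{-1}p*:\ p\in H^2\}\oplus\operatorname{Lie}G.$$
So there are unique regular vector fields with
$$\omega(\mathsf R_a)=z^{-1}p_a*,\qquad\omega(\mathsf R_r)=r.$$
Up to the conventions for the frame, these are the equations of [AMSY, Theorem 1]. The field $\mathsf R_r$ generates left multiplication on $G$. On the formal section $\gamma=B^{-1}$ we have $F_{g,n}^{\rm alg}=F_{g,n}$ and $\mathsf R_a=\partial/\partial t^a$.

We claim that, on all of $\mathsf T$,
$$\mathsf R_aF^{\rm alg}_{g,n}=F^{\rm alg}_{g,n+1}(p_a,\dots).\tag{5.3}$$
To the vectors $w=z1,\ p_a,\ p^a/z,\ \mathrm{pt}/z^2$ attach the operators
$$\hat w=\partial_y,\quad \partial_a,\quad v^a/\hbar,\quad (1-y)/\hbar.$$
They satisfy the Heisenberg relations for the form $\operatorname{Res}\eta(w(-z),w'(z))$. So each infinitesimally symplectic $r$ of degree zero has a quadratic operator $\hat r$ with $[\hat r,\hat w]=\widehat{rw}$. It is unique up to a *scalar*, meaning a term independent of $v$ and $y$. For $r=z^{-1}p_a*$ we have
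$$\hat r=(1-y)\partial_a-C_{abc}v^bv^c/2\hbar.$$

By Lemma 6, the operator $\hat\gamma$ through which $\gamma\in G$ acts satisfies $\hat\gamma\hat w\hat\gamma^{-1}=b(\gamma)\widehat{\gamma w}$. Hence $\hat\gamma\hat r\hat\gamma^{-1}=\widehat{\gamma r\gamma^{-1}}$ up to a scalar.

Lemma 6 also shows that each $r\in\operatorname{Lie}G$ acts on $Z$ by $\hat r$ plus a scalar. To eliminate the derivative in $\hbar$, use the homogeneity
$$\big(2\hbar\partial_\hbar+v^a\partial_a-(1-y)\partial_y\big)Z=(1-\chi/24)Z.$$
For $X$ itself, (1.1) shows that $\partial/\partial t^a$ acts on $Z$ by $\widehat{z^{-1}p_a*}$ plus a scalar.

Embed the coordinate ring of $\mathsf T$ in $\mathcal O[q^{-1}]\otimes\Bbbk[G]$, and use $\gamma B$ as the coordinate on $G$. The preceding facts show that every vector field $\xi$ acts on $Z$ by $\widehat{\omega(\xi)}$ plus a scalar. Take $\xi=\mathsf R_a$ and compare coefficients in $\log Z$. Every term of the sum in (1.1) depends on $v$ or $y$, so the scalar plays no role. This proves (5.3).

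Write $\mathsf R_aF_1^{\rm alg}$ for $F^{\rm alg}_{1,1}(p_a)$. Lemma 6 and (5.3) give, for $g\ge2$ and $r=r_S$ with $S^a=S=0$,
$$\mathsf R_rF_g^{\rm alg}=\tfrac12S^{ab}\Big(\mathsf R_a\mathsf R_bF^{\rm alg}_{g-1}+\sum_{j=1}^{g-1}\mathsf R_aF^{\rm alg}_j\,\mathsf R_bF^{\rm alg}_{g-j}\Big).\tag{5.4}$$
They also give, for $r$ independent of $z$ with $r1=r_0\cdot1$,
$$\mathsf R_{r_\ell}F_g^{\rm alg}=0,\qquad\mathsf R_rF_g^{\rm alg}=(2g-2)\,r_0\,F_g^{\rm alg}.\tag{5.5}$$
These are the algebraic anomaly equations of [AMSY]. This proves (3).

### 5.4 Convergence

Set $z=1$ and $\Psi=B\mathcal S_X$. Then $\theta_i\Psi=\omega_i\Psi-\Psi p_i$. The $\omega_i$ are algebraic power series, hence convergent.

Sum over $i$, put $p=\sum p_i$, and let a subscript $(l)$ denote the part of total degree $l$ in $q$. We obtain
$$(l-\operatorname{ad}p)\Psi_{(l)}=\sum_{j\ge1}\Big(\sum_i\omega_i\Big)_{(j)}\Psi_{(l-j)}.$$
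Since $p$ is nilpotent, the operators $(l-\operatorname{ad}p)^{-1}$ are uniformly bounded for $l\geq1$. So $\Psi$ converges, by the method of majorants.

The matrices $B$ and $\mathcal S_X$ are the two block triangular factors of $\Psi$, the second being unipotent. Near the identity they are rational functions of $\Psi$. So they converge, and so does $\sigma$, which is a component of $\mathcal S_X1$. Thus $q\mapsto Q$ is an analytic change of coordinates, and the finitely many generators of $\mathcal R$ converge on a common polydisc. This proves (4).

### 5.5 The transcendence degree

Let $M_0$ be the field generated over $\Bbbk$ by all $F_{g,n}$ with $2g-2+n>0$. It suffices to show that $M_0(\exp F_1)$ has transcendence degree at most $a_h$. We know that
$$M_0\subset\operatorname{Frac}\mathcal R,\qquad \operatorname{trdeg}\operatorname{Frac}\mathcal R\le h+\dim G=a_h.$$
If $\operatorname{trdeg}M_0<a_h$, we are done. So assume that $\operatorname{trdeg}M_0=a_h$. Then $\mathcal R$ is algebraic over $M_0$. We show that $\exp F_1$ is algebraic over $\operatorname{Frac}\mathcal R$.

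Let $\mathcal E\subset\Bbbk[[Q]]$ be the ring of series whose coefficients lie in some finitely generated subring of $\Bbbk$. By Ionel–Parker [IP], the Gopakumar–Vafa invariants $n_{g,d}$ of $X$ are integers. In $F_{g,n}$, the Gopakumar–Vafa formula weights $j$-fold covers by $j^{2g-3+n}$, and this exponent is nonnegative. Hence $F_{g,n}\in\mathcal E$. The non-classical factor of $\exp F_1$ is
$$\prod_d(1-Q^d)^{-n_{0,d}/12-n_{1,d}},$$
which also lies in $\mathcal E$.

By Eisenstein's argument, every $f\in\Bbbk[[Q]]$ algebraic over $\mathcal E$ lies in $\mathcal E$. Indeed, choose a polynomial $\mathcal P$ over $\mathcal E$ with $\mathcal P(f)=0$ and $\mathcal P'(f)\ne0$. Let $c_0Q^\mu$ be the lowest term of $\mathcal P'(f)$ in the degree-lexicographic order. For $|\nu|>|\mu|$, Taylor's formula shows that $-c_0f_\nu$ is the coefficient of $Q^{\mu+\nu}$ in $\mathcal P(f_{<\nu})$. By induction, all $f_\nu$ lie in one finitely generated ring.

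It follows that $\mathcal R\subset\mathcal E$. In particular $q_i,\varpi,\det J\in\mathcal E$, so $\mathcal E$ has the same description in the variables $q$.

Divide $\exp(F_1)\,(\varpi^{3+h-\chi/12}\det J)^{1/2}$ by its leading term, which is a constant times a fractional monomial in $q$. The result is a series $\varphi=1+O(q)$ in $\mathcal E$. By (5.2), the rank one connection $d-d\log\varphi$ is algebraic on $\operatorname{Spec}\mathcal A[q^{-1}]$, and so is defined over a number field. Modulo almost every prime it has the nonzero formal solution $\varphi$. Hence its $p$-curvatures vanish for almost all primes.

Grothendieck's $p$-curvature conjecture holds for rank one connections on smooth varieties over number fields [CC, An, Bo]: such a connection has algebraic solutions. So $\varphi$ is algebraic over $\Bbbk(q)$, and $\exp F_1$ is algebraic over $\operatorname{Frac}\mathcal R$. This proves (5) and completes the proof of Theorem B. ∎

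## 6. Proof of Theorem C

We compute $u$, $\sigma$ and $e_0$ for the host of §2, and apply Proposition 5 with a different field $\mathbb K$.

### 6.1 The host as a toric complete intersection

Let $\alpha$ index the divisors that cut out $X$ in $P'$, and let $L_\alpha$ be their classes. Thus $\alpha$ is either one of the indices $j$ or an added coordinate.

The host $Y$ lies in a toric orbifold $W$ over $P'$. The Cox coordinates of $W$ are those of $P$, together with the following four for each $\alpha$.

| coordinate | class | $\mathbb C^*$-weight |
|---|---|---|
| $w_\alpha$ | $U_\alpha$ | $0$ |
| $w'_\alpha$ | $V_\alpha$ | $0$ |
| $n^-_\alpha$ | $L_\alpha+\rho V_\alpha-U_\alpha$ | $-1$ |
| $n^+_\alpha$ | $U_\alpha-\epsilon_\alpha\rho V_\alpha$ | $1$ |

Here $\epsilon_\alpha=1$ for an added coordinate, and $\epsilon_j=0$.

For an added coordinate, the blow-up and the root construction are toric, and that coordinate pulls back to $n_\alpha^+n_\alpha^-$. For an index $j$, we embed the blow-up in the usual $\mathbb P^1$-bundle over $P'\times\mathbb P^1$ and take the root there. Then $Y\subset W$ is given by the invariant equations
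$$f_j\,(w_j')^\rho=n_j^+n_j^-.$$
Their classes $E_j=L_j+\rho V_j$ are globally generated.

The class $-K_W-\sum E_j=-K_{P'}+\sum(U_\alpha+V_\alpha)$ is ample on $W$, by the argument following (2.1). For an index $j$, the fibre is now a toric surface whose nef cone is spanned by $U_j$ and $V_j$. Choose the $p_i$ of §3 to be a basis of $\operatorname{Pic}(W)_{\mathbb Q}$ consisting of ample classes.

We use the mirror theorem for complete intersections of globally generated line bundles in toric stacks [CCIT]. It says that the series
$$I_Y=\sum_\beta q^\beta\,\frac{\prod_j(E_j)_{E_j\cdot\beta}}{\prod_{\mathsf D}(\mathsf D)_{\mathsf D\cdot\beta}}\,\mathbf 1_\beta$$
defines a point of Givental's cone of $Y$. Here $\mathsf D$ runs over the toric divisors of $W$, the class $\beta$ lies in its Mori cone, and $\mathbf 1_\beta$ is the unit of the corresponding inertia sector. The untwisted terms are those with $\beta$ integral. The theorem holds $\mathbb C^*$-equivariantly: the twisted statement in [CCIT] is equivariant, and the passage to $Y$ is functoriality of virtual classes for an invariant section.

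Before the equivariant parameter is specialized, $I_Y$ is homogeneous of degree zero for the grading $\deg q^\beta=(-K_W-\sum E_j)\cdot\beta$. This degree is positive for $\beta\neq0$. So $I_Y=1+\tau/z+O(z^{-2})$ with $\tau$ as allowed in §3.1. Consequently
$$I_Y=\mathcal S_Y(-z)^{-1}1.\tag{6.1}$$

### 6.2 Restriction to $X$

Write an integral class as $\beta=(d,m,m')$. Here $d$ is its image in $P'$, $m_\alpha=U_\alpha\cdot\beta$ and $m'_\alpha=V_\alpha\cdot\beta$. Put $s^{(m,m')}=q^{(0,m,m')}$.

The equivariant classes $U_\alpha$ and $V_\alpha$ vanish on $X$. So only terms with $m,m'\ge0$ and $d$ in the Mori cone of $P$ survive restriction. Using $(a)_{n+n'}=(a)_n(a+nz)_{n'}$, we find
$$I_Y|_X=\sum_d\frac{q^{(d,0,0)}I_d}{\prod_\alpha(L_\alpha-1)_{L_\alpha\cdot d}}\ \Phi\big|_{\xi_\alpha=L_\alpha+(L_\alpha\cdot d)z},\tag{6.2}$$
where
$$\Phi=\sum_{m,m'\geq0}\frac{s^{(m,m')}}{m!\,m'!\,z^{|m|+|m'|}}\ \frac{\prod_j(\xi_j)_{\rho m'_j}}{\prod_\alpha(\xi_\alpha-1)_{\rho m'_\alpha-m_\alpha}\,(1)_{m_\alpha-\epsilon_\alpha\rho m'_\alpha}}.$$

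**Lemma 7.** *The series $z\log\Phi$ lies in $\mathbb Q[[\xi,z,s]]$.*

*Proof.* Apart from powers of $z$, the denominators in $\Phi$ are units at $\xi=z=0$. So it suffices to exclude poles along $z=0$. For this we may replace the arguments $a$ of the symbols $(a)_n$ by independent variables.

Expand $\log((a)_n/a^n)$ in $z$. The power sums $\sum_{j=1}^nj^l$ are polynomials in $n$ of degree $l+1$, and the same polynomials apply for negative $n$. Hence $z\log((a)_n/a^n)$ is a power series in $(nz,z)$ of order at least two.

After rescaling $s$, we can therefore write $\Phi=\Phi_1$, where
$$\Phi_\lambda=\exp\big(\lambda\,\mathcal G(z\vartheta,z)/z\big)\,e^{\sum s_i/z},\qquad\vartheta_i=s_i\partial/\partial s_i,$$
and $\mathcal G$ is a power series of order at least two. The series $f=z\log\Phi_\lambda$ satisfies
$$\partial_\lambda f=\mathcal G(z\vartheta+\vartheta f,\ z)\cdot1,\qquad f|_{\lambda=0}=\sum s_i.$$
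By induction, no coefficient of $f$ in $\lambda$ has a pole at $z=0$. Each coefficient in $s$ and $z$ is polynomial in $\lambda$, so we may put $\lambda=1$. ∎

Write
$$z\log\Phi=\tilde u(s)+\sum_\alpha\zeta_\alpha(s)\xi_\alpha+\zeta(s)z+\text{terms of order at least two in }(\xi,z),$$
and define
$$x^d=q^{(d,0,0)}\prod_\alpha\big(-e^{\zeta_\alpha(s)}\big)^{L_\alpha\cdot d}.$$
This embeds $\Bbbk[[s]][[x]]$ in $\mathcal O$. Formula (6.2) becomes
$$I_Y|_X=e^{\tilde u/z}\Big(e^{\zeta}\,e^{\sum\zeta_\alpha L_\alpha/z}\,I_X(x,z)+\text{terms of positive degree}\Big).$$

On the other hand, $\mathcal S_Y^{-1}=\mathcal S_F^{-1}R^{-1}$. So (6.1) and Lemma 4 give
$$I_Y|_X=e^{u/z}\Big(c_1e_0\,\mathcal S_X(-z)^{-1}1+\text{terms of positive degree}\Big),$$
with $c_1\in\Bbbk^\times$ and $\mathcal S_X(-z)^{-1}1=1+\sigma/z+\cdots$.

The $H^0$-components of the two brackets are units in $\mathcal O[[z]]$. Hence $e^{(u-\tilde u)/z}$ has no pole, and $u=\tilde u(s)$. Comparing degree zero parts gives
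$$c_1e_0=e^{\zeta(s)}\varpi_0(x),\qquad\sigma=\sum\zeta_\alpha L_\alpha+\sigma_0(x).\tag{6.3}$$
The normal bundle of $X$ is $\bigoplus L_\alpha$ in weight $-1$ and is trivial in weight $1$. So (4.1) is exactly the mirror map $Q^d=x^de^{\sigma_0(x)\cdot d}$.

### 6.3 Rationality

Let $\mathbb F=\operatorname{Frac}\Bbbk[[s]]$ and $\mathbb K=\mathbb F(q)$. This differential field contains $u$. Proposition 5 gives an element $B_1\in G(\mathcal O)$, and we may take $\mathcal A=\mathbb F[q^{\pm1},\delta_1^{-1}]$ for a single Laurent polynomial $\delta_1$. By Proposition 5(c) and (6.3), the vector $B_1(\varpi_0\cdot1)$ is defined over $\mathbb K$.

We first replace $B_1$ by a matrix independent of $s$. Each $a\in\operatorname{Pic}P$ defines a derivation $x^d\mapsto(a\cdot d)x^d$ that kills $s$. It is a linear combination of the $\theta_i$. Let $\nabla^X_a$ be the corresponding covariant derivative.

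Choose monomials $a^I$ in such classes that form a basis of $H^{\rm ev}(X)$, and define
$$E(a^I)=(-z\nabla^X)^I(\varpi_0\cdot1).$$
The operator $E$ has degree zero, has coefficients in $\mathbb Q[[x]]$, and is the identity at $x=0$. Since $B_1\nabla^XB_1^{-1}$ is defined over $\mathbb K$, so is $B_1E$. Thus $E^\dagger E=(B_1E)^\dagger B_1E$ is defined over the local ring $\mathbb K\cap\mathbb Q[[x]]$.

Set $z=1$ and apply symplectic Gram–Schmidt to this form, along the degree flag and starting with the vector $1$. We obtain a degree zero matrix $E'$, polynomial in $z$ and defined over the same local ring, with $E'1=1$ and $EE'\in G$. Put $B=(EE')^{-1}$. Then
$$B\in G(\mathbb Q[[x]]),\qquad b(B)=\varpi_0,\qquad BB_1^{-1}\in G(\mathbb K).$$
After enlarging $\delta_1$, conclusions (a) and (b) of Proposition 5 hold for $B$.

It remains to eliminate $s$. The ring $\mathbb F[q^{\pm1}]$ is finite free over $\mathbb F[x^{\pm1}]$, with a basis of monomials in $q$. These monomials remain independent over $\operatorname{Frac}\Bbbk[[s]][[x]]$, because their exponents lie in distinct cosets of the lattice of integral classes. Replacing $\delta_1$ by its norm and clearing denominators, we may assume that $\delta_1\in\Bbbk[[s]][x^{\pm1}]$.

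Let $f\in\mathbb Q[[x]]$ be a coefficient of $(B\bullet\Omega^X)_{g,n}$. By Proposition 5(b), after replacing $\delta_1$ by a fixed power, $\delta_1^{2g-2+n}f$ is a Laurent polynomial in $x$ over $\mathbb F$, of degree $O(2g-2+n)$.

Let $\delta(x)$ be the coefficient of the lowest $s$-monomial of $\delta_1$, for some monomial order. Since $f$ is independent of $s$, taking lowest terms shows that $\delta^{2g-2+n}f$ is a Laurent polynomial with the same degree bound. A further norm makes $\delta$ rational over $\mathbb Q$. The same argument applies to the connection matrix.

Finally, $f_g=\int_{\overline M_g}(B\bullet\Omega^X)_{g,0}$ by §5.2. This proves Theorem C. ∎
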